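\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\abar}{\bar{a}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Least Area Catenoids and Helicoids]
{Least Area Catenoids and Helicoids in Hyperbolic Space}
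\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53A10, 49Q05}

\begin{abstract}
We determine which spherical catenoids and which helicoids in hyperbolic
space minimize area.
\begin{enumerate}
\item For each $n\geq2$ there are constants $0<a_c(n)<a_L(n)$ such that the
spherical catenoid of neck radius $a$ in $\HH^{n+1}$ is stable exactly when
$a\geq a_c(n)$, and area minimizing exactly when $a\geq a_L(n)$.
\item Every stable helicoid in $\HH^3$ is area minimizing, and it is the only
minimal surface with its asymptotic boundary.
\item For an unstable helicoid, we find all connected properly embedded stable
minimal surfaces with the same asymptotic boundary. They are area minimizing
disks: two that are invariant under the screw motions, and two one-parameter
families, each of which foliates the region between these two.
\end{enumerate}
The last result disproves the folklore conjecture that no Jordan curve at
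infinity bounds a one-parameter family of minimal surfaces in $\HH^3$.
\end{abstract}

\maketitle

%====================================================================
\section{Introduction}

In $\R^3$ the catenoid and the helicoid are both unstable, so neither minimizes
area. Their hyperbolic counterparts, studied by Mori \cite{Mor81,Mor82} and by
do Carmo and Dajczer \cite{dCD83}, come in one-parameter families, and their
behavior depends on the parameter.

Let $\CC_a\subset\HH^{n+1}$, $n\geq 2$, be the spherical catenoid at distance
$a>0$ from its rotation axis. For $\abar\geq0$ and $s\in\R$, let $G_s$ be the
screw motion of $\HH^3$ that translates by $s$ along a fixed axis and rotates by
$\abar s$ about it. The helicoid $\Hcal_{\abar}$ is swept out under these
motions by a geodesic that meets the axis orthogonally. In the upper half space
model its asymptotic boundary is the double spiral
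\begin{equation*}
  \Gamma_{\abar}=\{\pm e^{(1+i\abar)t}\ |\ t\in\R\}\cup\{0,\infty\}\ .
\end{equation*}
This curve is a quasicircle, being the image of $\R\cup\{\infty\}$ under
$z\mapsto z|z|^{i\abar}$. The following results are known in $\HH^3$.
\begin{enumerate}
\item There is a constant $a_c\approx0.49577$ such that $\CC_a$ is stable if
and only if $a\geq a_c$. This was proved by Wang \cite{Wan19}, who completed
the work of B\'erard and Sa Earp \cite{BSE10}.
\item $\CC_a$ is a least area annulus if $a\geq a_l\approx1.10055$
\cite{Wan19}. Later Wang \cite{Wan20} found the sharp constant
$a_L\approx0.847486$ for absolute area minimization.
\item $\Hcal_{\abar}$ is stable if and only if
$\abar\leq\abar_c=\coth a_c\approx2.1797$ \cite{Wan19}.
\item For $\abar<1$, Ripoll \cite{Rip89} foliated $\HH^3$ by minimal surfaces
invariant under the $G_s$. The principal curvatures of $\Hcal_{\abar}$ have
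maximum $\abar$, so for $\abar\leq1$ a theorem of Huang, Lowe and Seppi
\cite{HLS23} shows that $\Hcal_{\abar}$ is area minimizing and is the only
minimal surface asymptotic to $\Gamma_{\abar}$.
\end{enumerate}

The proofs of (1) and (2) use explicit estimates that are special to $\HH^3$.
We first obtain both sharp thresholds in every dimension. In this paper
\emph{area minimizing} always means absolutely area minimizing, with competitors
of any topology (see \S\ref{sub:basic}).

\begin{theorem}\label{thm:A}
For every $n\geq2$ there is a constant $a_c(n)>0$ such that
\begin{enumerate}
\item $\CC_a\subset\HH^{n+1}$ is unstable, with Morse index one, if $a<a_c(n)$;
\item $\CC_a\subset\HH^{n+1}$ is stable if $a\geq a_c(n)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:B}
For every $n\geq2$ there is a constant $a_L(n)>a_c(n)$, determined by the unique
zero of the function \eqref{eq:L}, such that $\CC_a\subset\HH^{n+1}$ is area
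minimizing if and only if $a\geq a_L(n)$.
\end{theorem}

Thus in every dimension some stable catenoids fail to minimize area. For
helicoids there is no such gap. The next theorem extends the range $\abar\leq1$
in (4) to the optimal one.

\begin{theorem}\label{thm:C}
The following conditions on $\abar\geq0$ are equivalent:
\begin{enumerate}
\item $\abar\leq\abar_c$, that is, $\Hcal_{\abar}$ is stable;
\item $\Hcal_{\abar}$ is area minimizing;
\item every properly immersed minimal surface in $\HH^3$ with asymptotic
boundary $\Gamma_{\abar}$ has image $\Hcal_{\abar}$.
\end{enumerate}
\end{theorem}

When $\abar>\abar_c$, one may ask which surfaces take the place of the helicoid.
Our last theorem gives the full list.

\begin{theorem}\label{thm:D}
Let $\abar>\abar_c$. There are properly embedded area minimizing disks
$\Sigma^+,\Sigma^-,\Dcal^+,\Dcal^-$ in $\HH^3$, all with asymptotic boundary
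$\Gamma_{\abar}$, that have the following properties.
\begin{enumerate}
\item $\Sigma^+$ and $\Sigma^-$ are disjoint and invariant under all $G_s$. They
bound an open region $W$ containing $\Hcal_{\abar}$, and every properly immersed
minimal surface with asymptotic boundary $\Gamma_{\abar}$ lies in
$\overline W$.
\item Each of the families $\{G_s\Dcal^+\}_{s\in\R}$ and
$\{G_s\Dcal^-\}_{s\in\R}$ foliates $W$. The leaf $G_s\Dcal^\pm$ converges to
$\Sigma^\pm$ as $s\to-\infty$, and to $\Sigma^\mp$ as $s\to+\infty$.
\item Every connected properly embedded stable minimal surface with asymptotic
boundary $\Gamma_{\abar}$ is one of the surfaces $\Sigma^\pm$, $G_s\Dcal^\pm$.
\end{enumerate}
\end{theorem}

Huang, Lowe and Seppi \cite[\S1.3]{HLS23} record the folklore conjecture that no
Jordan curve in $\partial_\infty\HH^3$ bounds a one-parameter family of minimal
surfaces. They construct a quasicircle that bounds uncountably many stable
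minimal disks, and they note that their example is compatible with the
conjecture. Theorem~\ref{thm:D} shows that the conjecture is false.

\begin{corollary}
For each $\abar>\abar_c$, the quasicircle $\Gamma_{\abar}$ bounds a smooth
one-parameter family of pairwise disjoint area minimizing disks.
\end{corollary}

\begin{remark}
The curve $\Gamma_{\abar}$ is analytic except at two points. The corollary says
nothing about curves that are smooth everywhere, or about families of closed
minimal surfaces in hyperbolic $3$-manifolds. We also do not classify the
unstable surfaces asymptotic to $\Gamma_{\abar}$.
\end{remark}

\begin{remark}
The preprint \cite[Theorem 1.2]{GKRB26} states that $\HH^3$ is foliated by
invariant minimal surfaces for every $\abar$. We do not use this statement.
Such a foliation exists for $\abar\leq\abar_c$ (see \S\ref{sub:barrier}), but it
cannot exist for $\abar>\abar_c$: the leaf through the axis would be a rotated
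copy of $\Hcal_{\abar}$, and the leaves of a minimal foliation are stable.
\end{remark}

\noindent\textbf{Outline of the proofs of the theorems.}
Both symmetry groups reduce the minimal surface equation to the geodesic
equation of a metric $h(R)^2dR^2+R^2d\phi^2$. For catenoids, $\log h$ is a
concave function of $\log R$. This forces the width of the catenoid to have a
single critical point, and Theorem~\ref{thm:A} follows by the Jacobi field
method of \cite{BSE10}. For Theorem~\ref{thm:B} we build a calibration from a
distance function on the orbit space.

A scaling identity carries the information about the width over to screw
motions. This supplies barriers, and an existence argument then gives
Theorem~\ref{thm:C}. For Theorem~\ref{thm:D} we show that a stable solution is
either invariant or transverse to all orbits. Here we borrow the Liouville
argument of \cite{BCN97}, in the form used for De Giorgi's conjecture in
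\cite{AC00}. Transverse solutions are compared by the flux method of Jenkins
and Serrin \cite{JS66}. The disks $\Dcal^\pm$ are analogous to the heteroclinic
minimizers that Bangert \cite{Ban89} found in gaps between periodic ones.

\medskip
\noindent\textbf{Plan of the paper.}
\begin{itemize}
\item \S\ref{sec:prelim} collects standard facts and describes the two orbit
spaces.
\item \S\ref{sec:A} and \S\ref{sec:B} contain the proofs of
Theorems~\ref{thm:A} and~\ref{thm:B}.
\item \S\ref{sec:C} and \S\ref{sec:D} contain the proofs of
Theorems~\ref{thm:C} and~\ref{thm:D}.
\item \S\ref{sec:tech} proves three technical lemmas used along the way.
\end{itemize}

%====================================================================
\section{Preliminaries}\label{sec:prelim}

\subsection{Basic theory of minimal hypersurfaces}\label{sub:basic}

A two-sided minimal hypersurface $\Sigma\subset\HH^{n+1}$ is \emph{stable} if
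\begin{equation*}
  Q(f)=\int_\Sigma\bigl(|\nabla f|^2-(|A|^2-n)f^2\bigr)\geq0
  \quad\text{for all } f\in C_0^\infty(\Sigma)\ .
\end{equation*}
Its \emph{Morse index} is the index of $Q$. A \emph{Jacobi field} is a solution
of $\Delta_\Sigma f+(|A|^2-n)f=0$. The normal component of a Killing field, or
of a variation through minimal hypersurfaces, is a Jacobi field. We call
$\Sigma$ \emph{area minimizing} if $\Area(D)\leq\mathbf M(T)$ for every compact
smooth domain $D\subset\Sigma$ and every compactly supported integral current
$T$ with $\partial T=\partial D$. Here $\mathbf M$ denotes mass.

A connected properly embedded surface separates $\HH^3$, so it is two-sided.
We shall use the following standard results.
\begin{itemize}
\item[(F1)] A connected complete two-sided minimal hypersurface is stable if and
only if it has a positive Jacobi field \cite{FCS80}.
\item[(F2)] There is a universal bound for $|A|$ on complete two-sided stable
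minimal surfaces in $\HH^3$ \cite{Sch83}. Hence a sequence of properly embedded
stable minimal surfaces with locally bounded area has a subsequence that
converges smoothly, with finite multiplicity, to a properly embedded stable
minimal surface (possibly empty or disconnected).
\item[(F3)] A smooth Jordan curve in $\HH^3$ bounds a compactly supported
integral current of least mass, whose support is a smooth embedded minimal
surface away from the curve. Suppose that the sets $E_j$ have area minimizing
boundary in open sets increasing to $\HH^3$. Then a subsequence converges in
$L^1_{\mathrm{loc}}$ to a set $E$ whose boundary is smooth, properly embedded
and area minimizing, and $\partial E_j\to\partial E$ locally in the Hausdorff
sense \cite[\S34, \S37]{Sim83}.
\item[(F4)] A properly immersed minimal surface lies in the closed convex hull
of its boundary and its asymptotic boundary. The convex hull of a Jordan curve
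$\Gamma\subset\partial_\infty\HH^3$ has asymptotic boundary $\Gamma$ (see
\cite{And82}).
\end{itemize}

\subsection{Geodesics of a metric of revolution}

Let $h$ be a smooth positive function on $(0,\infty)$ with a limit at $0$.
Assume that $h(x)$ and $xh'(x)$ are bounded, that $h(x)\to0$ as $x\to\infty$,
and that $\int_1^\infty h=\infty$. Consider the metric
\begin{equation}\label{eq:g}
  g=h(R)^2dR^2+R^2d\phi^2\ .
\end{equation}
The quantity $R^2\dot\phi$ is constant along a unit speed geodesic. So a
geodesic on which $\phi$ is not constant is, up to a translation in $\phi$, one
of the curves
\begin{equation*}
  \sigma_c=\{\phi=\pm\rho(c,R),\ R\geq c\}\ ,\qquad
  \rho(c,R)=\int_c^R\frac{c\,h(x)\,dx}{x\sqrt{x^2-c^2}}\ ,\qquad c>0\ .
\end{equation*}
We call the point $(R,\phi)=(c,0)$ the \emph{vertex} of $\sigma_c$. The half
width of $\sigma_c$ is
\begin{equation}\label{eq:width}
  \varrho(c)=\rho(c,\infty)=\int_1^\infty\frac{h(cy)\,dy}{y\sqrt{y^2-1}}\ .
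\end{equation}
By dominated convergence, $\varrho(0^+)=\frac\pi2h(0^+)$, $\varrho(\infty)=0$,
and
\begin{equation}\label{eq:width'}
  \varrho'(c)=\int_1^\infty\frac{h'(cy)\,dy}{\sqrt{y^2-1}}
             =\int_c^\infty\frac{h'(x)\,dx}{\sqrt{x^2-c^2}}\ .
\end{equation}
Write $\rho(c,R)$ as $\varrho(c)$ minus an integral over $(R,\infty)$. This
shows that $\rho(0,R):=\lim_{c\to0}\rho(c,R)=\varrho(0^+)$, and that
\begin{equation}\label{eq:rhoc}
  \partial_c\rho(c,R)=\varrho'(c)-\int_R^\infty
  \frac{x\,h(x)\,dx}{(x^2-c^2)^{3/2}}\ ,\qquad R>c\ .
\end{equation}
We parametrize each $\sigma_c$ by arc length from its vertex. The derivative of
this parametrization in $c$ is the \emph{variation field} of $\sigma_c$.

\begin{lemma}\label{lem:fol}
\begin{enumerate}
\item If $\varrho'(c)\leq0$, the variation field is everywhere transverse to
$\sigma_c$. If $\varrho'(c)>0$, it is tangent to $\sigma_c$ at exactly two
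points, one on each side of the vertex.
\item If $c_0\geq0$ and $\varrho'<0$ on $(c_0,\infty)$, then the curves
$\sigma_c$ with $c>c_0$ foliate $\{R>c_0,\ |\phi|<\rho(c_0,R)\}$. On this
region $c$ is a smooth function without critical points.
\end{enumerate}
\end{lemma}

\begin{proof}
At the vertex the variation field is $\partial_R$, which is normal to
$\sigma_c$. Elsewhere it is tangent exactly when $\partial_c\rho(c,R)=0$. By
\eqref{eq:rhoc}, $\partial_c\rho(c,\cdot)$ increases strictly from $-\infty$ to
$\varrho'(c)$, which gives (1). In (2), for fixed $R$ the function
$\rho(\cdot,R)$ decreases strictly on $[c_0,R]$ from $\rho(c_0,R)$ to $0$. So
each point of the region lies on exactly one curve, and (1) gives the rest.
\end{proof}

\subsection{Spherical catenoids in $\HH^{n+1}$}\label{sub:cat}

Fix a geodesic, which we call the axis. Let $r$ be the distance to the axis, $t$
the arc length coordinate of the nearest point on it, and $\omega\in S^{n-1}$
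the angular coordinate. The hyperbolic metric is
\begin{equation*}
  dr^2+\cosh^2r\,dt^2+\sinh^2r\,d\omega^2\ .
\end{equation*}
The area of a hypersurface of revolution is $|S^{n-1}|$ times the length of its
generating curve in the metric $g=\sinh^{2n-2}r\,(dr^2+\cosh^2r\,dt^2)$. The
hypersurface is minimal exactly when this curve is a geodesic \cite{HL71}. The
metric $g$ has the form \eqref{eq:g} with
\begin{equation}\label{eq:hcat}
  \phi=t\ ,\qquad R=\sinh^{n-1}r\cosh r\ ,\qquad
  h=\frac{\sinh r}{n-1+n\sinh^2r}\ .
\end{equation}
Here $h(0^+)=0$, and $R^{1/n}h(R)\to1/n$ as $R\to\infty$. The catenoid $\CC_a$
is generated by $\sigma_c$, where
\begin{equation}\label{eq:ac}
  c=\sinh^{n-1}a\,\cosh a\ .
\end{equation}

\subsection{Helicoidal surfaces in $\HH^3$}\label{sub:hel}

Let $n=2$ and $\omega=(\cos\theta,\sin\theta)$. In the upper half space model,
$(r,t,\theta)$ is the point $(e^{t+i\theta}\tanh r,\ e^t\sech r)$. We have
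\begin{equation}\label{eq:hess}
\begin{aligned}
  \nabla^2t&=-\tanh r\,(dr\otimes dt+dt\otimes dr)\ ,\\
  \nabla^2\theta&=-\coth r\,(dr\otimes d\theta+d\theta\otimes dr)\ .
\end{aligned}
\end{equation}
In particular $dt$ and $\nabla^2t$ are bounded on $\HH^3$. The eigenvalues of
$\nabla^2(r^2)$ are $2$, $2r\coth r$ and $2r\tanh r$, so
\begin{equation}\label{eq:r2}
  \Delta_S(r^2)\geq2\quad\text{on every minimal surface }S\ .
\end{equation}

The motions $G_s(r,t,\theta)=(r,t+s,\theta+\abar s)$ are generated by the
Killing field $K=\partial_t+\abar\,\partial_\theta$, and
$|K|^2=\cosh^2r+\abar^2\sinh^2r$. In $\HH^3$, the words \emph{invariant} and
\emph{orbit} will refer to this group. Put $\phi=\theta-\abar t+\pi/2$. The
orbit space is a plane $P$ with polar coordinates $(r,\phi)$. If
$\Pi:\HH^3\to P$ is the projection, then $(\Pi,t)$ identifies $\HH^3$ with
$P\times\R$, and $G_s$ becomes translation in $t$. We regard functions on $P$ as
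invariant functions on $\HH^3$. The helicoid $\Hcal_{\abar}$ is the preimage of
the line $\{\phi=\pm\pi/2\}$ through the origin.

Let $R=\sinh r\cosh r$. Then $|\nabla\phi|=|K|/R$. The preimage of a curve is
minimal exactly when the curve is a geodesic of $|K|^2$ times the quotient
metric, that is, of
\begin{equation*}
  g=|K|^2dr^2+R^2d\phi^2\ .
\end{equation*}
This is a smooth complete metric on $P$. It has the form \eqref{eq:g} with
\begin{equation}\label{eq:hhel}
  h=\frac{|K|}{\cosh2r}=\sqrt{\frac{1+\abar^2}{2}}\,\frac{\sqrt{w-k}}{w}\ ,
  \qquad w=\sqrt{1+4R^2}\ ,\qquad k=\frac{\abar^2-1}{\abar^2+1}\ .
\end{equation}
Now $h(0^+)=1$, so $\varrho(0^+)=\pi/2$, and $h=O(R^{-1/2})$ at infinity.

Two half turns preserve $\Hcal_{\abar}$ and $\Gamma_{\abar}$. In the coordinates
$(r,\phi,t)$ they are
\begin{equation*}
  \tau(r,\phi,t)=(r,\phi+\pi,t)\ ,\qquad
  \iota(r,\phi,t)=(r,\pi-\phi,-t)\ .
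\end{equation*}
The first fixes the axis, and the second fixes the geodesic
$\beta=\Hcal_{\abar}\cap\{t=0\}$.

%====================================================================
\section{Stability of Spherical Catenoids}\label{sec:A}

In this section and the next, $h$ is given by \eqref{eq:hcat}. By
Lemma~\ref{lem:catwidth} there is a number $c_1>0$ such that
\begin{equation}\label{eq:unimodal}
  \varrho'>0\ \text{ on }(0,c_1)\ ,\qquad
  \varrho'<0\ \text{ on }(c_1,\infty)\ .
\end{equation}
Let $a_c(n)$ correspond to $c_1$ under \eqref{eq:ac}. For $n=2$ this is the
constant $a_c$ of \cite{Wan19}.

\begin{proof}[\bf Proof of Theorem~\ref{thm:A}]
The normal component of the variation field is a Jacobi field on $\CC_a$. If
$a\geq a_c(n)$, it has no zeros by Lemma~\ref{lem:fol}, so $\CC_a$ is stable by
(F1). If $a<a_c(n)$, it vanishes on the boundary of a compact domain and not in
the interior. That domain has first Dirichlet eigenvalue zero, so every larger
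domain is unstable.

It remains to show that the index is at most one. Let $(r(s),t(s))$ be the
generating curve, parametrized by hyperbolic arc length with $t(0)=0$ and
$t'>0$. A unit normal is
$\nu=t'\cosh r\,\partial_r-(r'/\cosh r)\,\partial_t$. Expansion in spherical
harmonics splits $Q$ into one-dimensional forms $Q_0\leq Q_1\leq\cdots$, indexed
by the degree, and $Q_0$ occurs once.

Let $V$ generate the translations along the geodesic that leaves the axis
orthogonally at $t=0$ in the $i$-th coordinate direction. Then
$V(r)=\omega_i\cosh t$ and $V(t)=-\omega_i\sinh t\tanh r$, so
\begin{equation*}
  \inner V\nu=(t'\cosh r\cosh t+r'\sinh r\sinh t)\,\omega_i\ .
\end{equation*}
The coefficient of $\omega_i$ is positive, because $r't\geq0$. Thus the
Euler--Lagrange equation of $Q_1$ has a positive solution, and $Q_1\geq0$. The
Jacobi field $\inner{\partial_t}\nu=-r'\cosh r$ vanishes only at $s=0$, so
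$Q_0(f)\geq0$ whenever $f(0)=0$. Hence $Q\geq0$ on a subspace of codimension
one.
\end{proof}

\begin{remark}
Let two totally geodesic hyperplanes be at distance $d>0$. By
\eqref{eq:unimodal}, their spheres at infinity bound exactly two, one or no
spherical catenoids, according as $d$ is less than, equal to or greater than
$2\varrho(c_1)$.
\end{remark}

%====================================================================
\section{Least Area Spherical Catenoids}\label{sec:B}

\subsection{Comparison of lengths}

Define
\begin{equation}\label{eq:L}
  L(c)=c\,\varrho(c)-\int_0^c\varrho(x)\,dx\ ,\qquad c>0\ .
\end{equation}

\begin{lemma}\label{lem:L}
The function $L$ has a unique zero $c_2$, and $c_2>c_1$. It is positive on
$(0,c_2)$ and negative on $(c_2,\infty)$.
\end{lemma}

\begin{proof}
We have $L(0^+)=0$ and $L'(c)=c\varrho'(c)$. So $L$ increases on $(0,c_1)$ and
decreases afterwards. By \eqref{eq:width} and dominated convergence,
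$c^{1/n}\varrho(c)$ tends to a limit $B>0$ as $c\to\infty$. Hence
$L(c)\sim-\frac{B}{n-1}c^{1-1/n}\to-\infty$.
\end{proof}

Let $a_L(n)$ correspond to $c_2$ under \eqref{eq:ac}. The $g$-length of
$\sigma_c$ from its vertex to the level $R$ is
\begin{equation*}
  \ell(c,R)=\int_c^R\frac{x\,h(x)\,dx}{\sqrt{x^2-c^2}}\ .
\end{equation*}
The number $\ell(0,R)=\int_0^Rh$ is the length of a segment $\phi=\text{const}$
that runs to the axis. Such a segment generates a totally geodesic disk. The
function
\begin{equation*}
  \ell(c,R)-c\rho(c,R)=\int_c^Rh(x)\frac{\sqrt{x^2-c^2}}{x}\,dx
\end{equation*}
has derivative $-\rho(c,R)$ with respect to $c$. Therefore, if $0\leq b<c<R$,
and if either $b=0$ or $\rho(b,R)=\rho(c,R)$, then
\begin{equation}\label{eq:compare}
  \ell(c,R)-\ell(b,R)=\int_b^c\bigl(\rho(c,R)-\rho(x,R)\bigr)dx
  <\int_b^c\bigl(\varrho(c)-\varrho(x)\bigr)dx\ .
\end{equation}
The inequality comes from \eqref{eq:rhoc}. Taking $b=0$ in the equality, we also
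get
\begin{equation}\label{eq:limit}
  \lim_{R\to\infty}\bigl(\ell(c,R)-\ell(0,R)\bigr)=L(c)\ .
\end{equation}

\begin{lemma}\label{lem:dist}
Let $c\geq c_2$ and $R>c$. The $g$-distance from the point
$p=(R,\rho(c,R))$ of $\sigma_c$ to the line $Z=\{\phi=0\}$ equals $\ell(c,R)$.
\end{lemma}

\begin{proof}
As a function of $b$, the last integral in \eqref{eq:compare} has derivative
$\varrho(b)-\varrho(c)$. By \eqref{eq:unimodal} this is first negative and then
positive on $(0,c)$. So the integral is at most the larger of its values at
$b=0$ and $b=c$, which are $L(c)\leq0$ and $0$. Thus $\ell(c,R)<\ell(b,R)$ for
every $b$ allowed in \eqref{eq:compare}.

In particular $\ell(c,R)<\ell(0,R)$. The paths from $p$ of length at most
$\ell(c,R)$ therefore stay in a compact subset of $(0,\infty)\times\R$, and
there is a shortest path from $p$ to $Z$. It meets $Z$ orthogonally, so it is
the arc of some $\sigma_b$ between the vertex and $p$, with
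$\rho(b,R)=\rho(c,R)$. We have just excluded $b<c$. We cannot have $b>c$
either, because $\rho(\cdot,R)$ decreases strictly on $[c_1,R]$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

Let $D_R$ be the compact part of $\CC_a$ cut off at the level $R$, so that
$\Area(D_R)=2|S^{n-1}|\,\ell(c,R)$. The two totally geodesic disks with the same
boundary have total area $2|S^{n-1}|\,\ell(0,R)$. If $a<a_L(n)$, then $L(c)>0$,
and by \eqref{eq:limit} the disks have less area than $D_R$ for large $R$.

Now let $a\geq a_L(n)$, and put $u=\sgn(\phi)\dist_g(\cdot,Z)$. This function is
$1$-Lipschitz for $g$. It satisfies $|u|\leq\ell(0,R)$ at the level $R$, since a
path may descend to a very small level and cross to $Z$ there. So for each
$\varepsilon>0$ the function
$u_\varepsilon=\sgn(u)\max(|u|-\varepsilon,0)$ vanishes near the axis. Let $\mu$
be the volume form of $S^{n-1}$, pulled back by $\omega$. Then
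$\eta=u_\varepsilon\mu$ is a locally Lipschitz $(n-1)$-form on $\HH^{n+1}$, and
\begin{equation*}
  |d\eta|=\frac{|\nabla u_\varepsilon|}{\sinh^{n-1}r}
         =|du_\varepsilon|_g\leq1\quad\text{almost everywhere.}
\end{equation*}
Let $T$ be a compactly supported integral current with
$\partial T=\partial D_R$. Mollifying $\eta$ and applying Stokes' theorem gives
$|\int_{\partial D_R}\eta|\leq\mathbf M(T)$. For small $\varepsilon$,
Lemma~\ref{lem:dist} shows that the left side is
$2|S^{n-1}|(\ell(c,R)-\varepsilon)$. Letting $\varepsilon\to0$, we obtain
$\Area(D_R)\leq\mathbf M(T)$. Every compact domain of $\CC_a$ lies in some
$D_R$, so $\CC_a$ is area minimizing.\qed

%====================================================================
\section{Least Area Helicoids}\label{sec:C}

In this section and the next we use the notation of \S\ref{sub:hel}. Thus $h$
is given by \eqref{eq:hhel}. We write $\Gamma=\Gamma_{\abar}$.

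\subsection{Barriers}\label{sub:barrier}

Recall that $\varrho(0^+)=\pi/2$ and $\varrho(\infty)=0$.
Lemma~\ref{lem:helwidth} leaves two cases.
\begin{itemize}
\item If $\abar\leq\abar_c$, then $\varrho'<0$ on $(0,\infty)$. We put $c_*=0$.
\item If $\abar>\abar_c$, then $\varrho$ first increases and then decreases. We
let $c_*$ be the unique positive solution of $\varrho(c_*)=\pi/2$.
\end{itemize}
In both cases $\varrho'<0$ and $\varrho<\pi/2$ on $(c_*,\infty)$. By
Lemma~\ref{lem:fol}, the geodesics $\sigma_c$ with $c>c_*$ foliate
\begin{equation*}
  U^+=\{R>c_*,\ |\phi|<\rho(c_*,R)\}\subset P\ .
\end{equation*}
Put $U^-=\tau(U^+)$. In the first case, $P\setminus(U^+\cup U^-)$ is the line
$\Pi(\Hcal_{\abar})$. In the second case it is the closure of an open strip
$\Omega$, which contains that line and is bounded by $\sigma^+=\sigma_{c_*}$ and
$\sigma^-=\tau(\sigma^+)$. We then set
\begin{equation*}
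  \Sigma^\pm=\Pi^{-1}(\sigma^\pm)\ ,\qquad W=\Pi^{-1}(\Omega)\ .
\end{equation*}
The surfaces $\Sigma^\pm$ are properly embedded minimal disks with asymptotic
boundary $\Gamma$. Since $\pi/2-\rho(c_*,R)=O(R^{-3/2})$, we have
\begin{equation}\label{eq:thin}
  \phi=\pm\pi/2+O(e^{-3r})\quad\text{on }\overline\Omega\ ,
  \text{ as } r\to\infty\ .
\end{equation}

\begin{proposition}\label{prop:barrier}
If $S$ is a properly immersed minimal surface without boundary and
$\partial_\infty S\subset\Gamma$, then $\Pi(S)$ is disjoint from $U^+\cup U^-$.
\end{proposition}

\begin{proof}
By symmetry it is enough to treat $U^+$. Suppose that $p\in S$ and
$\Pi(p)\in U^+$. Regard $c$ as a function on $U^+$, and choose $c'$ with
$c_*<c'<c(p)$.

The convex hull $Y$ of $\Gamma$ is invariant and contains $S$. We may identify
$\Pi(Y)$ with $Y\cap\{t=0\}$. By (F4) this is a closed set on which
$\cos\phi\to0$ as $r\to\infty$. On the closed set $\{c\geq c'\}$ we have
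$|\phi|\leq\varrho(c')<\pi/2$. Hence $\Lambda=\Pi(Y)\cap\{c\geq c'\}$ is a
compact subset of $U^+$.

The function $c$ need not attain a maximum on $S$, so we perturb it. For a
function $F$ with $dF\neq0$, let $\Mcal(F)$ be the trace of $\nabla^2F$ on
$\ker dF$. We have $\Mcal(c)=0$, since the level sets of $c$ are minimal. Let
$\nabla^\top$ denote the gradient along these level sets. Then
\begin{equation*}
  \frac{d}{d\varepsilon}\Big|_{\varepsilon=0}
  \Mcal(c+\varepsilon e^{\lambda\phi})
  =e^{\lambda\phi}\bigl(\lambda^2|\nabla^\top\phi|^2+O(\lambda)\bigr)
  \quad\text{as }\lambda\to\infty\ ,
\end{equation*}
uniformly on $\Pi^{-1}(\Lambda)$. Also $\nabla^\top\phi\neq0$, because
$R^2\dot\phi=c$ along $\sigma_c$. Fix $\lambda$ so that this derivative has a
positive lower bound, and put
\begin{equation*}
  F=c+\varepsilon e^{\lambda\phi}-\delta\sqrt{1+t^2}\ .
\end{equation*}
The gradient and Hessian of $\sqrt{1+t^2}$ are bounded. So if we choose first
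$\varepsilon>0$ and then $\delta>0$ small enough, we have $dF\neq0$ and
$\Mcal(F)>0$ on $\Pi^{-1}(\Lambda)$, and $F(p)$ exceeds the supremum of $F$ on
$\Pi^{-1}(\Lambda)\cap\{c=c'\}$.

Since $S$ is proper and $F\to-\infty$ as $|t|\to\infty$, the function $F$
attains a maximum on $S\cap\Pi^{-1}(\Lambda)$. At that point $c>c'$, so it is a
local maximum on $S$, and $TS=\ker dF$ there. Therefore
$0\geq\Delta_SF=\Mcal(F)>0$, a contradiction.
\end{proof}

\subsection{An area minimizing surface through a ruling}

We follow Anderson's exhaustion method \cite{And82}, with boundary curves chosen
so that the solutions contain a prescribed geodesic segment.

\begin{proposition}\label{prop:exist}
For every $\abar\geq0$ there is a connected properly embedded area minimizing
surface $\Dcal$ with $\beta\subset\Dcal$ and
$\partial_\infty\Dcal\subset\Gamma$.
\end{proposition}

\begin{proof}
Let $N_j=\{r<j\}$, and let $\gamma_j$ be the boundary of the smooth disk
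$D_j=\{t=r\cos\phi,\ r\leq j\}$. The curve $\gamma_j$ is preserved by $\iota$,
and it meets each orbit in $\partial N_j$ once. Let $T_j$ be a current of least
mass bounded by $\gamma_j$, and let $S_j$ be its support. By \eqref{eq:r2},
$S_j\setminus\gamma_j\subset N_j$.

\begin{claim}
If each of $S$ and $S'$ is one of the sets $S_j$, $\iota(S_j)$, then
$S\cap G_sS'=\emptyset$ for all $s\neq0$.
\end{claim}

Suppose not. After exchanging $S$ and $S'$ if necessary, there is a largest
$s>0$ for which they meet. The intersection is compact, and it lies in $N_j$
because $\gamma_j\cap G_s\gamma_j=\emptyset$. By the strong maximum principle,
near a common point the two surfaces either coincide or one passes to both sides
of the other. In the second case they would still meet for slightly larger $s$.
So the intersection is a closed minimal surface. This contradicts
\eqref{eq:r2} and proves the claim.

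By the claim, each orbit meets $S_j$ at most once. The cycle $T_j-D_j$ is the
boundary of a compactly supported integer valued function. Hence in $N_j$, with
a suitable orientation, $T_j$ is the boundary of an integer valued function that
is locally constant off $S_j$, equals $1$ for $t\ll0$ and equals $0$ for
$t\gg0$. It follows that each orbit in $N_j$ meets $S_j$ exactly once, and that
this function is the characteristic function of a set $E_j$.

An orbit through a point of $\beta\cap N_j$ is preserved by $\iota$. If it meets
$S_j$ at $t=t_0$, then it meets $\iota(S_j)$ at $t=-t_0$, and the claim gives
$t_0=0$. Thus $\beta\cap N_j\subset S_j$. By (F3), a subsequence of the $S_j$
converges to a properly embedded area minimizing surface that contains $\beta$.
Let $\Dcal$ be the component containing $\beta$.

Every accumulation point of a sequence $p_j\in\gamma_j$ lies in $\Gamma$.
Indeed, if $t(p_j)$ is bounded then $\cos\phi(p_j)=t(p_j)/j\to0$, and if
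$t(p_j)\to\pm\infty$ then $p_j$ tends to an end of the axis. So each point of
$\partial_\infty\HH^3\setminus\Gamma$ has a half space neighborhood that misses
$\gamma_j$ for large $j$. By (F4) it also misses $S_j$. Hence
$\partial_\infty\Dcal\subset\Gamma$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}

Let $\abar\leq\abar_c$, and let $S$ be a nonempty properly immersed minimal
surface with $\partial_\infty S\subset\Gamma$. By
Proposition~\ref{prop:barrier} its image lies in $\Hcal_{\abar}$. The image is
open and closed in $\Hcal_{\abar}$, so it equals $\Hcal_{\abar}$. This proves
(3). Applying it to the surface $\Dcal$ of Proposition~\ref{prop:exist} proves
(2).

Let $\abar>\abar_c$. Then $\Hcal_{\abar}$ is unstable by \cite{Wan19}, so (2)
fails. The surfaces $\Sigma^\pm$ show that (3) fails.\qed

%====================================================================
\section{Stable Surfaces Asymptotic to Unstable Helicoids}\label{sec:D}

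Throughout this section $\abar>\abar_c$, and $S$ is a connected properly
embedded stable minimal surface with $\partial_\infty S\subset\Gamma$. By
Proposition~\ref{prop:barrier}, $S\subset\overline W$. Let $\nu$ be a unit
normal, and consider the Jacobi field $\zeta=\inner K\nu$.

By Lemma~\ref{lem:sheets}, far from the axis $S$ consists of finitely many
graphs $\phi=\phi_i(r,t)$ over $[r_0,\infty)\times\R$, which we call
\emph{sheets}. Let $m_\pm$ be the number of sheets on which $\phi\to\pm\pi/2$.
Then $\partial_\infty S=\Gamma$ if and only if $m_+\geq1$ and $m_-\geq1$.

\subsection{The Jacobi field of the screw motion}

\begin{lemma}\label{lem:liouville}
Either $\zeta\equiv0$, or $\zeta$ has no zeros.
\end{lemma}

\begin{proof}
By (F1) there is a positive Jacobi field $\varphi$. The quotient
$q=\zeta/\varphi$ satisfies $\dv_S(\varphi^2\nabla q)=0$. Multiplying by
$\chi^2q$, where $\chi$ is Lipschitz with compact support, and using the
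Cauchy--Schwarz inequality, we get
\begin{equation*}
  \int_S\chi^2\varphi^2|\nabla q|^2\leq4\int_S\zeta^2|\nabla\chi|^2\ .
\end{equation*}
Let $B_j$ be the ball of radius $j$ in $\HH^3$ about the point $r=t=0$. Take
$\chi=1$ on $B_j$ and $\chi=0$ outside $B_{2j}$, with $|\nabla\chi|\leq1/j$.
Since $|t|\leq2j$ on $B_{2j}$, Lemma~\ref{lem:sheets}(3) shows that the right
side is $O(1/j)$. Hence $q$ is constant.
\end{proof}

Call a curve in $P$ a \emph{hairpin} if it is a rotated copy of some $\sigma_c$
with $\varrho(c)=\pi$. Both ends of a hairpin tend to the same direction $\phi$.
Its \emph{inside} is the component of its complement that contains the origin.
The inside reaches infinity only in that one direction.

\begin{lemma}\label{lem:inv}
If $\zeta\equiv0$, then $S=\Pi^{-1}(\sigma)$, where $\sigma$ is $\sigma^+$,
$\sigma^-$ or a hairpin. In the last case $\partial_\infty S\neq\Gamma$.
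\end{lemma}

\begin{proof}
The surface $S$ is invariant, so $\sigma=\Pi(S)$ is a complete embedded geodesic
in $\overline\Omega$. It misses the origin, for otherwise $S$ would be the
unstable surface $\Hcal_{\abar}$. So it is a rotated copy of some $\sigma_c$,
and $\varrho(c)\leq\pi$ because it is embedded. Its ends tend to directions in
$\{\pm\pi/2\}$, so $2\varrho(c)$ is $\pi$ or $2\pi$. In the first case $c=c_*$
and $\sigma=\sigma^\pm$. In the second case $\sigma$ is a hairpin, and one of
$m_\pm$ is zero.
\end{proof}

\subsection{Transverse solutions}

\begin{lemma}\label{lem:graph}
Suppose that $\zeta$ has no zeros and that $\partial_\infty S=\Gamma$. Then $S$
is the graph $\{t=f\}$ of a smooth function $f$ on $\Omega$, and $f$ tends to
$+\infty$ on one of the curves $\sigma^\pm$ and to $-\infty$ on the other.
\end{lemma}

\begin{proof}
The surface $S$ separates $\HH^3$, and all orbits cross it in the same
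direction. So each orbit meets $S$ at most once, and $S$ is the graph of a
smooth function $f$ on a connected open set $\Omega'\subset\Omega$. Since $S$ is
closed, $|f|\to\infty$ at every point of $\partial\Omega'$. The volume element
of $\HH^3$ is $R\,dr\,d\phi\,dt$, so by \eqref{eq:thin}
\begin{equation}\label{eq:flux}
  \int_S|\zeta|=\int_{\Omega'}R\,dr\,d\phi<\infty\ .
\end{equation}

\emph{Step 1: limits of translates.}
Let $s_j\to+\infty$ or $s_j\to-\infty$. By (F2) and Lemma~\ref{lem:sheets}(2), a
subsequence of $G_{-s_j}S$ converges smoothly, with finite multiplicity, to a
properly embedded stable minimal surface in $\overline W$. The sheets of $S$
pass to the limit. So, counted with multiplicity, the limit has $m_\pm\geq1$
sheets in the directions $\pm\pi/2$, and in particular it is not empty. By
\eqref{eq:flux}, $K$ is tangent to the limit. By Lemma~\ref{lem:inv}, each of
its components lies over $\sigma^+$, $\sigma^-$ or a hairpin.

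Call the curves obtained in this way \emph{upper} limit curves if
$s_j\to+\infty$, and \emph{lower} limit curves if $s_j\to-\infty$. A point of
$P$ lies on an upper (lower) limit curve exactly when it is a limit of points
$x_j\in\Omega'$ with $f(x_j)\to+\infty$ (respectively $-\infty$). Hence
$\partial\Omega'$ is the union of all limit curves.

\emph{Step 2: no limit curve is a hairpin.}
Suppose that a hairpin $\sigma$ is a limit curve. The set $\Omega'$ is
connected, misses $\sigma$, and reaches infinity in both directions. So it
misses the inside of $\sigma$. If a hairpin $\sigma'$ is also a limit curve,
then $\sigma'\subset\overline{\Omega'}$ misses the inside of $\sigma$. The
inside of $\sigma$ is then contained in the inside of $\sigma'$, and by symmetry
$\sigma'=\sigma$. Thus $\sigma$ is the only such hairpin.

Each of $\Sigma^\pm$ has one sheet in each direction, while $\Pi^{-1}(\sigma)$
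has two sheets in the same direction. Therefore $\Pi^{-1}(\sigma)$ has the same
multiplicity $|m_+-m_-|/2$ in every limit. It follows that $\sigma$ is both an
upper and a lower limit curve.

On the other hand, $\sigma\subset\overline\Omega$ is disjoint from $\sigma^\pm$,
because distinct geodesics cannot be tangent. So in a small disk about a point
of $\sigma$, the set $\Omega'$ is a half disk on which $|f|>1$. There $f$ has
constant sign, which is a contradiction.

\emph{Step 3.}
Now $\partial\Omega'\subset\sigma^+\cup\sigma^-$, so $\Omega'=\Omega$. The half
disk argument shows that $f$ tends to $+\infty$ or to $-\infty$ at each boundary
point, with a sign that is locally constant. Both signs occur, since there are
both upper and lower limit curves.
\end{proof}

\begin{lemma}\label{lem:unique}
Let $S_1=\{t=f_1\}$ and $S_2=\{t=f_2\}$ be two surfaces as in
Lemma~\ref{lem:graph}, and suppose that $f_1$ and $f_2$ both tend to $+\infty$
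on $\sigma^+$. Then $f_1-f_2$ is constant.
\end{lemma}

\begin{proof}
On $W$ put $v_i=t-f_i$ and $\nu_i=\nabla v_i/|\nabla v_i|$. The level sets of
$v_i$ are the minimal surfaces $G_sS_i$, so $\nu_i$ is invariant and
$\dv\nu_i=0$.

Let $p_j\in W$ converge to $p\in\Sigma^+$. Then $v_i(p_j)\to-\infty$. By the
smooth convergence in the proof of Lemma~\ref{lem:graph}, the plane orthogonal
to $\nu_i(p_j)$ converges to $T_p\Sigma^+$. Since $W$ is a half ball near $p$,
the field $\nu_i$ has a limit at $p$, which is a unit normal of $\Sigma^+$. This
normal points into $W$, because $v_i\to-\infty$ on $\Sigma^+$. In the same way
$\nu_i$ tends to the outward normal on $\Sigma^-$. So $\nu_1-\nu_2$ extends
continuously by zero to $\partial W$.

The vector field $X=\arctan(v_1-v_2)\,(\nu_1-\nu_2)$ is bounded and invariant,
and
\begin{equation*}
  \dv X=\frac{\inner{\nabla v_1-\nabla v_2}{\nu_1-\nu_2}}{1+(v_1-v_2)^2}
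       =\frac{(|\nabla v_1|+|\nabla v_2|)\,|\nu_1-\nu_2|^2}
             {2\,(1+(v_1-v_2)^2)}\geq0\ .
\end{equation*}
Integrate over $W\cap\{r<r_1,\ 0<t<1\}$, approximating $\partial W$ from inside.
The fluxes through $t=0$ and $t=1$ cancel, and the flux through $\partial W$ is
zero. By \eqref{eq:thin}, the part of the boundary in $\{r=r_1\}$ has area
$O(e^{-r_1})$. Letting $r_1\to\infty$, we get $\dv X=0$, so $\nu_1=\nu_2$. Since
$K(v_1)=K(v_2)=1$, this gives $dv_1=dv_2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:D}}

Statement (1) was proved in \S\ref{sub:barrier}.

The surface $\Dcal$ of Proposition~\ref{prop:exist} is stable and contains
$\beta$. So it has sheets in both directions, and
$\partial_\infty\Dcal=\Gamma$. It meets the axis, so by Lemma~\ref{lem:inv} its
Jacobi field $\zeta$ is not identically zero. By Lemmas~\ref{lem:liouville}
and~\ref{lem:graph}, $\Dcal$ is a graph over $\Omega$ with infinite boundary
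values of opposite signs. In particular it is a disk. The half turn $\tau$
exchanges $\sigma^+$ and $\sigma^-$. Of the two surfaces $\Dcal$ and
$\tau(\Dcal)$, let $\Dcal^+=\{t=f\}$ be the one for which $f\to+\infty$ on
$\sigma^+$, and let $\Dcal^-$ be the other.

The surfaces $G_s\Dcal^+=\{t=f+s\}$ foliate $W$. They bound the sets
\begin{equation*}
  \Pi^{-1}\bigl(\overline{U^+}\bigr)\cup\{p\in W\ |\ t<f+s\}\ .
\end{equation*}
These sets converge to one side of $\Sigma^+$ as $s\to-\infty$, and to one side
of $\Sigma^-$ as $s\to+\infty$. By (F3), $\Sigma^+$ and $\Sigma^-$ are area
minimizing, and $G_s\Dcal^+$ converges as stated. Applying $\tau$ completes the
proof of (2).

Finally let $S$ be as in (3). If $\zeta\equiv0$, then $S=\Sigma^\pm$ by
Lemma~\ref{lem:inv}. Otherwise Lemmas~\ref{lem:liouville}, \ref{lem:graph}
and~\ref{lem:unique} show that $S$ or $\tau(S)$ equals $G_s\Dcal^+$ for some
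$s$.\qed

%====================================================================
\section{Technical Lemmas}\label{sec:tech}

\subsection{Lemmas for \S\ref{sec:A} and \S\ref{sec:C}}

In the variable $\log c$, formula \eqref{eq:width} is a convolution. The next
lemma is a strict form, for this kernel, of Ibragimov's principle that
convolution with a log-concave function preserves unimodality \cite{Ibr56}.

\begin{lemma}\label{lem:catwidth}
Let $n\geq2$, and let $h$ be given by \eqref{eq:hcat}. There is a number $c_1>0$
such that $\varrho'>0$ on $(0,c_1)$ and $\varrho'<0$ on $(c_1,\infty)$.
\end{lemma}

\begin{proof}
Put $z=n-1+n\sinh^2r$. From \eqref{eq:hcat},
\begin{equation*}
  \frac{Rh'(R)}{h(R)}=\frac{(n-1-n\sinh^2r)\cosh^2r}{z^2}
  =\frac1n\Bigl(-1+\frac{2n-3}{z}+\frac{2n-2}{z^2}\Bigr)\ .
\end{equation*}
This is a bounded, strictly decreasing function of $R$. So for each $y>1$, the
ratio $h(cy)/h(c)$ is strictly decreasing in $c$. In \eqref{eq:width'} write
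$ch'(cy)=\partial_y(h(cy)-h(c))$ and integrate by parts. The boundary terms
vanish, and we obtain
\begin{equation*}
  \frac{c\,\varrho'(c)}{h(c)}=\int_1^\infty
  \Bigl(\frac{h(cy)}{h(c)}-1\Bigr)\frac{y\,dy}{(y^2-1)^{3/2}}\ .
\end{equation*}
Hence $c\varrho'(c)/h(c)$ is strictly decreasing. It takes both signs, because
$\varrho>0$ and $\varrho(0^+)=\varrho(\infty)=0$.
\end{proof}

\begin{lemma}\label{lem:helwidth}
Let $h$ be given by \eqref{eq:hhel}. For every $c>0$, the derivative
$\varrho'(c)$ has the same sign as $k\cosh(2a_c)-\sqrt{1+4c^2}$. Moreover,
$k\cosh(2a_c)\leq1$ if and only if $\abar\leq\abar_c$.
\end{lemma}

\begin{proof}
Put $w_0=\sqrt{1+4c^2}$. The substitution $w=\sqrt{1+4x^2}$ in \eqref{eq:width'}
gives $\varrho'(c)=\sqrt{2(1+\abar^2)}\,I_k(w_0)$, where
\begin{equation*}
  I_k(w_0)=\int_{w_0}^\infty\frac{2k-w}{2w^2\sqrt{w-k}}\,
  \frac{dw}{\sqrt{w^2-w_0^2}}\ .
\end{equation*}
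If $k\leq0$, this is negative, as claimed. If $k>0$, rescaling $w$ gives
\begin{equation*}
  I_k(w_0)=k^{-3/2}I_1(w_0/k)\ .
\end{equation*}
For $n=2$ the function \eqref{eq:hcat} is $\sqrt{w-1}/(\sqrt2\,w)$. So the same
substitution shows that $\sqrt2\,I_1(\cosh2a)$ is the derivative of the half
width of the catenoid $\CC_a\subset\HH^3$ with respect to its parameter
\eqref{eq:ac}. By Lemma~\ref{lem:catwidth}, $I_1(x)$ has the sign of
$\cosh(2a_c)-x$ for all $x>1$. This proves the first assertion. For the second,
note that $k$ increases with $\abar$ and equals $1/\cosh(2a_c)$ when
$\abar=\coth a_c$.
\end{proof}

\subsection{A lemma for \S\ref{sec:D}}

\begin{lemma}\label{lem:sheets}
Let $\abar>\abar_c$, let $S\subset\overline W$ be a properly embedded stable
minimal surface, and let $\zeta=\inner K\nu$. Put
$S(t_0)=S\cap\{|t-t_0|\leq1\}$.
\begin{enumerate}
\item For some $r_0$, the set $S\cap\{r\geq r_0\}$ is a finite union of graphs
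$\phi=\phi_i(r,t)$ over $[r_0,\infty)\times\R$, with
$\phi_i=\pm\pi/2+O(e^{-3r})$.
\item For each $r_1$, the area of $S(t_0)\cap\{r\leq r_1\}$ is bounded
independently of $t_0$.
\item The integral $\int_{S(t_0)}\zeta^2$ is bounded independently of $t_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
All constants $C$ below are independent of $t$ and $t_0$. By \eqref{eq:hess} we
have $\nabla^2\phi=dr\otimes\alpha+\alpha\otimes dr$, where
$\alpha=\abar\tanh r\,dt-\coth r\,d\theta$. The form $\alpha$ is orthogonal to
$dr$, and $|\alpha|\leq C|\nabla\phi|$ for $r\geq1$. Since $S$ is minimal,
$\Delta_S\phi=-2\,dr(\nu)\,\alpha(\nu)$.

The component of $\nu$ orthogonal to $\nabla\phi$ has length
$|\nabla_S\phi|/|\nabla\phi|$. Both $\nabla r$ and $K$ are orthogonal to
$\nabla\phi$, and $|K|/|\nabla\phi|=R$. Therefore, for $r\geq1$,
\begin{equation*}
  |\Delta_S\phi|\leq C|\nabla_S\phi|\ ,\qquad |\zeta|\leq R\,|\nabla_S\phi|\ .
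\end{equation*}
So $\phi\mp\pi/2$ solves a linear elliptic equation with a bounded first order
term and no zeroth order term. By (F2), $S$ has bounded geometry. The interior
gradient estimate on intrinsic disks of a fixed radius, together with
\eqref{eq:thin}, gives $|\nabla_S\phi|\leq Ce^{-3r}$ for large $r$. Consequently
\begin{equation}\label{eq:decay}
  |\zeta|\leq Ce^{-r}\ ,\qquad
  \nu=\pm\frac{\nabla\phi}{|\nabla\phi|}+O(e^{-2r})\ .
\end{equation}

The unit vector $e_\theta=\partial_\theta/\sinh r$ satisfies
\begin{equation*}
  \frac{\inner{e_\theta}{\nabla\phi}}{|\nabla\phi|}
  =\frac{\cosh r}{|K|}\geq\frac{1}{\sqrt{1+\abar^2}}\ .
\end{equation*}
Hence $|\inner\nu{e_\theta}|\geq1/C$ on $S\cap\{r\geq r_0\}$ if $r_0$ is large.
The map $(r,t)$ from this set to $[r_0,\infty)\times\R$ is then a proper local
diffeomorphism, and so a trivial finite covering. This proves (1). On each sheet
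the induced metric is at most $C(dr^2+\cosh^2r\,dt^2)$, so the area element is
at most $Ce^r\,dr\,dt$. With \eqref{eq:decay}, this proves (2) and (3) for the
part of $S$ where $r\geq r_0$.

Since $\zeta$ is bounded where $r\leq r_0$, it remains to bound the area there.
Let
\begin{equation*}
  v=r^2+2-\varepsilon\sqrt{1+(t-t_0)^2}\ ,\qquad v_+=\max(v,0)\ .
\end{equation*}
By \eqref{eq:hess} and \eqref{eq:r2}, we can fix $\varepsilon\in(0,1/2)$,
independent of $t_0$, so that $\Delta_Sv\geq1$. Then
$\Delta_S(v_+^3)\geq3v_+^2$, and $v\geq1$ on $S(t_0)$. In $\{r\leq r_0\}$ the
function $v_+$ vanishes unless $|t-t_0|\leq(r_0^2+2)/\varepsilon$. The
divergence theorem gives
\begin{equation*}
  \Area\bigl(S(t_0)\cap\{r\leq r_0\}\bigr)
  \leq\int_{S\cap\{r\leq r_0\}}v_+^2
  \leq\int_{S\cap\{r=r_0\}}v_+^2\,|\nabla v|\ .
\end{equation*}
The last integrand is bounded, and it is supported on one arc of bounded length
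in each sheet. This completes the proof.
\end{proof}

%====================================================================
\end{document}
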